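\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

\title[The tilting module conjecture below $2h$]{The tilting module conjecture below twice the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donkin's tilting module conjecture is known to hold when $p\ge 2h-4$, where $h$ is the Coxeter number. We prove that the coefficient $2$ in this bound is optimal. For every large prime $p$ and every $n\ge p/2+C\sqrt p\log p$, some restricted simple $SL_n$-module has a tensor product with the Steinberg module that admits no good filtration. In this range the tilting module conjecture is therefore false, and the Steinberg quotients of tilting and projective characters do not all agree.
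\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $\Bbbk$ of characteristic $p>0$. Write $h$ for its Coxeter number, $G_1$ for its Frobenius kernel, $T$ for a maximal torus, and $\mathbb{X}_1$ for the set of restricted weights. The simple characters of $G$ are determined by the characters of the projective indecomposable $G_1T$-modules. Tilting characters, in turn, are accessible through $p$-Kazhdan--Lusztig polynomials. Donkin's tilting module conjecture \cite{D} connects the two by asserting that each projective indecomposable $G_1$-module is the restriction of a tilting module.

For $p\ge 2h-2$ this goes back to Jantzen \cite{J1}, and the bound has since been lowered only to $2h-4$ \cite{BNPS4}. The counterexamples in the literature all have $p<h$. This paper is about the primes in between.

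\subsection{Stating the problem}

Following Sobaje \cite{So}, for $\lambda\in\mathbb{X}_1$ we form the Steinberg quotients
\[
t(\lambda)=\frac{\ch T((p-1)\rho+\lambda)}{\ch\St},\qquad
q(\lambda)=\frac{\ch \widehat{Q}_1((p-1)\rho+w_0\lambda)}{\ch\St}.
\]
Consider the following statements.
\begin{enumerate}
\item[(A)] $t(\lambda)=q(\lambda)$ for all $\lambda\in\mathbb{X}_1$.
\item[(B)] $\St\otimes L(\lambda)$ has a good filtration (equivalently, is tilting) for all $\lambda\in\mathbb{X}_1$.
\end{enumerate}
Statement (A) is the tilting module conjecture, and (B) is one direction of Donkin's good $p$-filtration conjecture. Kildetoft and Nakano \cite{KN} proved that (A) implies (B). We ask how large $p$ must be, in terms of $h$, for these statements to hold.

\subsection{Main results}

\begin{theorem}\label{T:main}
There is a constant $C$ such that, for every sufficiently large prime $p$ and every
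\[
n\ \ge\ \frac p2+C\sqrt p\,\log p,
\]
both \textup{(A)} and \textup{(B)} are false for $SL_n$ in characteristic $p$.
\end{theorem}

Since $h=n$ for $SL_n$, this combines with \cite{BNPS4} to locate the point of failure.

\begin{cor}
Let $n(p)$ be the least $n$ for which \textup{(A)} fails for $SL_n$ in characteristic $p$. For large $p$,
\[
\frac p2+2\ <\ n(p)\ \le\ \frac p2+O(\sqrt p\log p).
\]
The same holds for \textup{(B)}. In particular, for no $\epsilon>0$ does $p\ge(2-\epsilon)h$ imply either statement.
\end{cor}

The proof has three parts. In Section \ref{S:summands} we show that (B), for a slightly larger general linear group, controls sums of images of Casimir operators on translation functors. In Section \ref{S:ext} we construct an extension of a restricted simple $GL_K$-module by a Frobenius twist $L(\sigma)^{(1)}$ with $\sigma_1-\sigma_K=K-4$. In Section \ref{S:counter} we join about $\sqrt p/2$ such extensions, with $K\approx\sqrt p$. The result is a quotient of two tilting modules with a simple submodule that no such quotient can have.

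\subsection{Relation to existing literature}

Statement (B) was proved by Andersen \cite{And} for $p\ge 2h-2$, and by Bendel, Nakano, Pillen and Sobaje \cite{BNPS1} for $p\ge 2h-4$. We know of no counterexample to (B) in the literature. The last four authors disproved (A), with $p=2$ or $3$, in every type other than $A_n$ and $B_2$ \cite{BNPS2,BNPS3}. They recently conjectured that (A) holds for all $p$ in type $A$, and for $p\ge h$ in every type \cite[Conjectures 4.2.1 and 4.4.2]{BNPS5}. Theorem \ref{T:main} disproves both conjectures.

Several ideas are borrowed. The $G$-structure of $\Ext^1_{G_1}$ between simple modules is already the source of the counterexamples in \cite{BNPS2,BNPS3}. Enlarging the rank in order to multiply by Euler classes, and reaching an integer of size $p$ in about $\log p$ steps, are ideas from Williamson's torsion explosion \cite{Wi}. Lemma \ref{L:couple} is a version of the relation for red strands in Webster's tensor product algebras \cite{We}.

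\section{Recollections}

Unexplained notation is as in \cite{rags}. From now on $p$ is large and we work with general linear groups, for which (B) is equivalent to its version for $SL_n$. The natural module is $V$, and $e_{ij}$ are the matrix units. We write $[\,\cdot\,]$ for classes in Grothendieck groups.

\subsection{Weights and beads}

The \emph{beads} of a dominant weight $\lambda$ are the integers $\lambda_i-i+1$, and the \emph{runner} of a bead is its residue modulo $p$. The \emph{gaps} are the differences of consecutive beads, so $\lambda$ is restricted when all gaps are at most $p$. The number of beads on each runner is constant on a block. For a factor of a Levi subgroup we keep the indices $i$ of the ambient group. This only amounts to a determinant twist.

\subsection{Translation functors}

Let $\Omega=\sum e_{ij}\otimes e_{ji}$ and $a\in\mathbb{Z}/p$. For a $GL_n$-module $M$, let $F_aM$ be the generalized $a$-eigenspace of $\Omega$ on $M\otimes V$, and $E_aM$ that of $-\Omega-n$ on $M\otimes V^*$. The nilpotent parts of these operators are called \emph{dots}. The letters of a word in these functors are numbered in the order in which they are applied. The \emph{polynomial} of $F_a^r$ or $E_a^r$ is $\prod_i(u-x_i)$, where $x_1,\dots,x_r$ are its dots.

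These functors make the category of modules a $2$-representation of $\widehat{\mathfrak{sl}}_p$; see \cite[\S\S5, 7.5]{CR} and \cite[\S6]{RW}. We use the following facts.

\begin{enumerate}
\item[(F1)] $E_a$ and $F_a$ are exact and biadjoint, and commute with contravariant duality. The Weyl factors of $F_a\Delta(\lambda)$ are obtained by raising one bead on runner $a$ by $1$, to a free position. If there are $r$ beads on $a$ and none on $a+1$, then $F_a^r$ is a sum of $r!$ copies of an equivalence.

\item[(F2)] There are natural maps $\psi_i$ exchanging letters $i$ and $i+1$ of a word in the $F_a$. Dots pass through $\psi_i$, except that $\psi_ix_{i+1}-x_i\psi_i=1=x_{i+1}\psi_i-\psi_ix_i$ for equal letters. We have $\psi_i^2=0$, $\pm(x_i-x_{i+1})$ or $1$ for equal, adjacent or distant letters. On the word $(a,a\pm1,a)$ we have $\psi_1\psi_2\psi_1-\psi_2\psi_1\psi_2=\pm1$.

\item[(F3)] Suppose $M$ has $e\ge1$ more beads on $a$ than on $a+1$. For suitable adjunction maps $\eta:M\to E_aF_aM$ and $\varepsilon:E_aF_aM\to M$, the map $\varepsilon E_a(x^i)\eta$ is zero for $i<e-1$ and a nonzero scalar for $i=e-1$. If moreover $M=F_aM'$, then $\varepsilon E_a(\psi)\eta=0$.

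\item[(F4)] If $M$ has no beads on $a$ and $r$ beads on $a+1$, then $(\mathrm{ev}\circ F_a(x^i))_{0\le i<r}$ is an isomorphism $F_aE_aM\to M^{\oplus r}$. Here $\mathrm{ev}$ is evaluation.

\item[(F5)] If $L$ is simple, with $n$ beads on $a$ and none on $a+1$, then $x^n=0$ on $F_aL$. For $n=2$, the image of $x$ is the socle of $F_aL$.

\item[(F6)] \cite{BK} The modules $F_aL(\lambda)$ and $E_aL(\lambda)$ are zero or have simple socle, according to the usual crystal rule on the sequence of runners of $\lambda$. One repeatedly cancels an $a+1$ against a later $a$. Then $F_a$ raises the last surviving $a$, and $E_a$ lowers the first surviving $a+1$.
\end{enumerate}

The graph automorphism of $GL_n$ turns statements about the $F_a$ into statements about the $E_a$.

\begin{lemma}\label{L:divide}
\textup{(1)} Let $f$ be a polynomial whose coefficients are commuting endomorphisms of $M$. If $f(x)=0$ on $F_aM$, then the polynomial of $F_a^r$ divides $f$ on $F_a^rM$.

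\textup{(2)} Suppose $F_aM=0$, and let $\Phi$ be a word in the $F_b$ with $b\ne a$. Let $f=\prod(u-x_i)$, taken over the letters of $\Phi$ adjacent to $a$. Then the polynomial of $F_a^r$ divides $f$ on $F_a^r\Phi M$.
\end{lemma}

\begin{proof}
By (F2), all divided differences of $f(x_1)$ vanish on $F_a^rM$. Newton's interpolation formula gives (1). For (2), moving the letter $a$ to the front of $F_a\Phi$ and back again gives $\pm f(x)$, and this map factors through $\Phi F_aM=0$.
\end{proof}

In particular, when $r$ beads move together along empty runners, successive steps have the same polynomial.

\begin{lemma}\label{L:thick}
Order the runners as $1<2<\dots<p$. Suppose every weakly increasing subsequence of the runner sequence of $\lambda$ has length at most $K$. If $\Phi$ is a word in $F_1,\dots,F_{p-1}$ and $\Phi L(\lambda)\neq0$, then $\Phi L(\lambda)$ has at most $K$ beads on each runner.
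\end{lemma}

\begin{proof}
By (F6), $L(\lambda)$ embeds in $\Phi'L'$, where $\Phi'$ is another such word and $L'$ is simple and killed by $E_1,\dots,E_{p-1}$. Crystal operators preserve the Robinson--Schensted shape. So the bead numbers of $L'$ form the shape of the runner sequence of $\lambda$, whose first part is at most $K$ by Schensted's theorem. The class $[L']$ generates the irreducible $\mathfrak{sl}_p(\mathbb C)$-module with this highest weight, and $[\Phi\Phi'L']$ is a nonzero weight vector in it.
\end{proof}

\subsection{The Steinberg block}

Embed $GL_m$ in the lower right corner of $GL_n$. We say that a $GL_m$-module has \emph{level $n$} if it is a direct summand of the restriction of $L\otimes Q$, for a restricted simple $GL_n$-module $L$ and a tilting $GL_n$-module $Q$. This property passes to summands and is preserved by all $E_a$ and $F_a$. By Smith's theorem \cite{Sm}, level $n$ implies level $n+1$.

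\begin{lemma}\label{L:level}
If \textup{(B)} holds for $GL_n$ and $M$ has level $n$, then $\St\otimes M$ is a tilting $GL_m$-module.
\end{lemma}

\begin{proof}
Tilting modules restrict to tilting modules on Levi subgroups. Up to a determinant twist, the Steinberg module of $GL_m$ is a summand of that of $GL_n$.
\end{proof}

For a restricted weight $\kappa$, define the exact functor
\[
\bM_\kappa(M)=\Hom_{G_1}\bigl(\St,\,M\otimes T((p-1)\rho-\kappa)\bigr)^{(-1)}.
\]

\begin{lemma}\label{L:M}
\begin{enumerate}
\item If $\tau$ is a weight of $\bM_\kappa(M)$, then $\kappa+p\tau\le\mu$ for some weight $\mu$ of $M$.
\item $\bM_\kappa(L(\kappa+p\sigma))\cong L(\sigma)$.
\item If $\St\otimes M$ is tilting, then so is $\bM_\kappa(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing highest weights gives (1) and $\bM_\kappa(L(\kappa))=\Bbbk$. Then (2) follows from Steinberg's tensor product theorem. The functor $\Hom_{G_1}(\St,-)^{(-1)}$ preserves tilting modules (cf.\ \cite[\S3.3]{So}). Since $\St$ is a summand of $\St\otimes\St^*\otimes\St$, this gives (3).
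\end{proof}

\section{Summands of restricted simple modules}\label{S:summands}

\subsection{Layers}

Let $H=GL_l\times GL_m\le GL_{l+m}$ and $V=V'\oplus V''$. Primes and double primes refer to the two factors. Grade a module by the sum of the first $l$ coordinates of its weights. The graded pieces, numbered $0,1,2,\dots$ from the top, are its \emph{layers}.

For an $H$-module $N$ lying in one block, let $M(N)$ be the parabolic Verma module for the distribution algebra, with top layer $N$. Let $\cL(N)$ be its quotient by the largest submodule that meets $N$ trivially. Then $\cL(L(\lambda')\boxtimes L(\lambda''))=L(\lambda)$ when $\lambda=(\lambda',\lambda'')$ is dominant. An endomorphism $f$ of $N$ induces an endomorphism of $\cL(N)$ with image $\cL(fN)$.

There is an exact sequence
\begin{equation}\label{E:verma}
0\to M(F'_aN)\to F_aM(N)\to M(F''_aN)\to0,
\end{equation}
compatible with dots.

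\begin{lemma}\label{L:couple}
Suppose $\cL(N)$ is finite dimensional.
\begin{enumerate}
\item If one factor of $H$ has no beads on $a$ or $a+1$, then $F_a\cL(N)\cong\cL(F_aN)$ and $E_a\cL(N)\cong\cL(E_aN)$. On the right, the functors act on the other factor.
\item Suppose the first factor has no beads on $a$ and $r$ beads on $a+1$. Let $g$ be a monic polynomial of degree $r$, with coefficients in $\operatorname{End}_H(N)$, that kills the dot of $E'_aN$. Then
\[
F_a\cL(N)\cong\cL\bigl(g(x)F''_aN\bigr),
\]
where $x$ is the dot of $F_a''$.
\end{enumerate}
These isomorphisms are natural in $N$ and compatible with dots.
\end{lemma}

\begin{proof}
By symmetry we need only treat $F_a$. One end of (\ref{E:verma}) vanishes, so $F_a\cL(N)$ is generated by the image of $F'_aN$ or of $F_a''N$. By contravariant duality it is $\cL$ of that image. In the first case the image is all of $F'_aN$, which lies in the top layer of $\cL(N)\otimes V$. It remains to prove (2), which for $r=0$ gives the rest of (1).

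Let $R$ be the kernel of $M(N)\to\cL(N)$. Layer $1$ of $M(N)$ is $N\otimes V'^*\otimes V''$. For $i,i'\le l<j,j'$ we have
\[
[e_{ij},e_{j'i'}]=\delta_{jj'}e_{ii'}-\delta_{ii'}e_{j'j}.
\]
Hence layer $1$ of $R$ is the direct sum over $b$ of the kernels of $x'-x$ on $E'_bF''_bN$, where $x'$ is the dot of $E'_b$. Only the summand $b=a$ survives $F'_a$.

The projection onto $M(N\otimes V'')$ restricts to $-\mathrm{ev}$ on $N\otimes V'^*\otimes V''\otimes V'$. So the kernel of $F''_aN\to F_a\cL(N)$ is the image under $\mathrm{ev}$ of the kernel of $x'-x$ on $F'_aE'_aF''_aN$. By (F4), the latter kernel is identified with the set of tuples $(w,xw,\dots,x^{r-1}w)$ such that $g(x)w=0$. Its image is therefore $\ker g(x)$.
\end{proof}

The sequence (\ref{E:verma}) also exists for baby Verma modules. So in (1), if $\cL(N)$ is generated by its top layer over the Lie algebra, then so is $F_a\cL(N)$.

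\subsection{Grassmannians}

Let $\Lambda(r,n)$ be the algebra generated by the coefficients of a monic polynomial $g$ of degree $r$, subject to $g\mid u^n$. It is the cohomology ring of a Grassmannian, so it is local and self-injective.

\begin{lemma}\label{L:grass}
Let $a_1,\dots,a_s$ be runners at mutual distance at least $3$. There is a restricted simple $GL_{ns}$-module $B$, with $n$ beads on each $a_i$, having the following property. Regard $F_{a_1}^r\cdots F_{a_s}^rB$ as a module over the coefficients of its $s$ polynomials. Then it has a summand $\Lambda(r,n)$ on which every one of these polynomials acts as $g$. The same holds for $E_{a_1-1}^r\cdots E_{a_s-1}^rB$.
\end{lemma}

\begin{proof}
Choose representatives $a_1<\dots<a_s<a_1+p$, and let $B$ be the Weyl module with beads $a_i+pj$, $0\le j<n$. Its highest weight is restricted and minimal in its block, so $B$ is simple. Put
\[
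\Psi_i=F_{a_{i+1}-1}^r\cdots F_{a_i+1}^rF_{a_i}^r,\qquad P=\Psi_1\cdots\Psi_{s-1}F^r_{a_s}B.
\]
Distant letters commute, so $P$ is obtained by applying a word to $F_{a_1}^r\cdots F_{a_s}^rB$. Over the coefficients it is thus a summand of a multiple of that module. It suffices to find the summand in $P$.

Write $\Psi_i=F^r_{a_{i+1}-1}\Psi_i'$. By (F1), $F_{a_{i+1}-1}\Psi'_iB=0$, because the target positions are occupied. The word defining $P$ can be reordered so that $F^r_{a_{i+1}-1}F^r_{a_{i+1}}\Psi'_i$ is applied first. Lemma \ref{L:divide} then shows that the polynomials of $F^r_{a_i}$ and $F^r_{a_{i+1}}$ agree on $P$. They divide $u^n$ by (F5), so $P$ is a $\Lambda(r,n)$-module.

The nil-Hecke algebra acts on $F_{a_s}^nB\ne0$ through its quotient by $x_1^n$. This quotient is a matrix algebra containing $\Lambda(r,n)$. Hence $\Lambda(r,n)$ acts faithfully on $F^r_{a_s}B$.

On the relevant part of the Grothendieck group, $\Psi_i$ is a nonzero multiple of the $r$th power of a root vector, applied in $\mathfrak{sl}_2$-weight $r$. So it kills no nonzero module. Thus $P$ is faithful, and therefore has a free summand.
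\end{proof}

\subsection{Networks}

Let $S$ be a restricted simple $GL_m$-module and let $W=\Phi S\neq 0$, where $\Phi$ is a word in the $F_a$. A \emph{port} is a subword $F_a^r$ such that the runners $a+1$ and $a+2$ are empty at every earlier stage. A runner is \emph{spare} if it is at distance more than $3$ from every runner that is occupied at some stage.

A \emph{network} is a finite bipartite multigraph, with \emph{upper} and \emph{lower} vertices and no isolated vertex. Some lower vertices are ports. These have valency one and distinct neighbours, and each carries its polynomial. Every other vertex $v$ carries an algebra $\Lambda(r_v,n_v)$ and its polynomial $g_v$. The \emph{module} of the network is the image of
\[
\prod_{\text{edges }vw}\Res(g_v,g_w)\quad\text{on}\quad W\otimes\bigotimes_v\Lambda(r_v,n_v),
\]
where $\Res$ is the resultant. Its \emph{size} is $\sum n_v\cdot\operatorname{valency}(v)$, summed over the vertices other than ports.

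\begin{prop}\label{P:network}
Suppose a network has $D$ edges and size $c$, and there are $3D$ consecutive spare runners. Then its module has level $m+c$.
\end{prop}

\begin{proof}
Give each edge a triple of runners $(a,a+1,a+2)$. For an edge at a port $F_a^r$ use that value of $a$. For the others use disjoint spare triples. Let $B_v$ be the module of Lemma \ref{L:grass}, placed on the runners $a+2$ of the edges at $v$ if $v$ is upper, and on the runners $a$ if $v$ is lower.

List the upper vertices so that the neighbours of ports occur in the order of those ports in $\Phi$. Concatenate the beads of the upper $B_v$, the lower $B_v$ and $S$, in that order. After shifting each group by a multiple of $p$, we obtain a restricted weight of $GL_{m+c}$.

We now remove the upper vertices one at a time. At each stage we have a module of level $m+c$ of the form $e(A\otimes\Phi'L)$. Here $L$ is the simple module for the remaining beads, $\Phi'$ is the word applied to them so far, $A$ is a vector space, and $e$ is the product of the resultants of the edges already treated.

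Let $v$ be the next vertex, so that $L=\cL(B_v\boxtimes L')$. If $v$ meets a port, first apply the letters of $\Phi$ up to that port. No letter of $\Phi'$ has touched a runner of $B_v$. By Lemma \ref{L:couple}(1), our module is
\[
\cL\bigl(B_v\boxtimes e(A\otimes\Phi'L')\bigr).
\]
For each edge $vw$, apply $E_{a+1}^{r_v}$ and then $F_a^{r_w}$. The first functor acts on $B_v$, by Lemma \ref{L:couple}(1). Its polynomial kills the dot of $E'_a$, by Lemma \ref{L:divide}(2). So Lemma \ref{L:couple}(2) applies to each letter of the second functor. Together these letters act on the second factor and multiply the top layer by the resultant of the two polynomials. Passing to the top layer completes the step.

When no upper vertices remain, apply the rest of $\Phi$. Then remove the lower $B_v$ by taking top layers, again using Lemma \ref{L:couple}(1). By Lemma \ref{L:grass}, the result has the module of the network as a summand.
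\end{proof}

\subsection{Sums of images}

Networks produce images of products of operators. In characteristic $p$ they also produce sums of images.

\begin{prop}\label{P:sum}
Let $x_1,\dots,x_s$ be dots on $W$, with $s\ge2$. Suppose that for each $j$ one of the following holds, and that no port is used for two values of $j$.
\begin{enumerate}
\item The polynomial of some port is $u-x_j$, and $x_j^{N_j}=0$.
\item For some dot $x'_j$, both $u-x'_j$ and $(u-x_j)(u-x'_j)$ are polynomials of ports, and all monomials of degree $N_j$ in $x_j,x'_j$ vanish.
\end{enumerate}
Assume $2\le N_j<p$. There is an absolute constant $C_0$ such that, if there are $C_0s\log p$ consecutive spare runners, then $\sum_jx_jW$ has level at most $m+C_0\log p\sum_jN_j$.
\end{prop}

\begin{proof}
We build a network step by step. The \emph{class} of a monic polynomial $f$ is $u^{\deg f}f(1/u)$.

\emph{The basic step.} Let $f$ be the polynomial of a vertex, or the product of two such polynomials on the same side. Suppose that $fg_0=u^n$ on the current module, with $g_0$ monic of degree $r$. Add a vertex $\Lambda(r,n)$ on the opposite side, joined once to each factor of $f$. Up to sign, $\Res(f,g)$ is the class of the diagonal in the square of the Grassmannian. It is killed by $g-g_0$, and it reduces to the socle of $\Lambda(r,n)$ when $f$ is replaced by a power of $u$. So the module is unchanged, and the new vertex has polynomial $g_0$. Its class is inverse to that of $f$.

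Consider classes whose coefficient of $u^i$ has degree $i$ in a graded ring vanishing above degree $N<p$. These form a group of exponent $p$. Suppose that at most three such classes are present. By repeated squaring, any element of the subgroup they generate can be placed on either side in $O(\log p)$ basic steps, all with $n=O(N)$. In the last step we may prescribe the degree of the polynomial, provided it is at least the degree of the class. We copy each port by one basic step at the outset, so that ports have valency one.

\emph{New variables.} For each $j$, construct an upper vertex with polynomial $g=u^{n}/u(u-x_j)$, where $n=N_j+2$. Join it to a new lower vertex $\Lambda(1,n)=\Bbbk[y_j]/(y_j^n)$. Multiplication by $g(y_j)$ replaces the current module $P$ by
\[
P[y_j]/\bigl(y_j(y_j-x_j)\bigr).
\]
Put $y'_j=x_j-y_j$. Then $y_jy'_j=0$ and $(1-y_ju)(1-y'_ju)=1-x_ju$. So we can construct a lower vertex with polynomial $u-y'_j$.

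Next add upper vertices $\Bbbk[z_j]/(z_j^2)$ for $1\le j\le s$. Put $z_{s+1}=(-1)^{s+1}z_1$. Since $1+z_1u=(1-z_1u)^{-1}$, we can also construct an upper vertex with polynomial $u-z_{s+1}$.

\emph{The last edges.} Join $y_j$ to $z_j$ and $y'_j$ to $z_{j+1}$. We have
\[
(y_j-z_j)(y'_j-z_{j+1})=-y_jz_{j+1}-y'_jz_j+z_jz_{j+1}.
\]
In the product over $j$ only two terms survive, because $z_j^2=0$. Up to sign the product is $e\,z_1\cdots z_s$, where
\[
e=\prod_jy_j-\prod_j(y_j-x_j).
\]
So the module of the network is the image of $e$ on the space of polynomials $w(y)$, with coefficients in $W$, of degree at most one in each $y_j$. Now
\[
e\,w(y)=e\,w(0)+\bigl(w(x)-w(0)\bigr)\,y_1\cdots y_s.
\]
The vectors $w(0)\in W$ and $w(x)-w(0)\in\sum x_jW$ can be chosen independently, and $y_1\cdots y_s$ does not occur in $e$. The image is therefore $eW\oplus\sum x_jW$.

The network has $O(s\log p)$ edges and size $O(\log p\sum N_j)$. Proposition \ref{P:network} finishes the proof.
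\end{proof}

\section{An extension with a large Frobenius twist}\label{S:ext}

Let $K=2k$, with $k\ge5$ and $K^2<p$. In one-line notation, define permutations
\begin{align*}
y&=(2k,\ k,k+1,\dots,2k-1,\ 1,2,\dots,k-1),\\
z&=(k,k-1,\dots,1,\ 2k,2k-1,\dots,k+1).
\end{align*}
Then $\ell(y)-\ell(z)=2k-1$.

\subsection{A Schubert variety}

Let $\mathrm{IC}_y$ be the intersection cohomology complex of the Schubert variety of $y$, with coefficients in any field.

\begin{lemma}\label{L:IC}
The stalk $\mathcal H^{-\ell(w)-1}(\mathrm{IC}_y)_w$ is nonzero for $w=z$. It is zero for $w=zs_i$, $i\ne k$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the standard flag. The Schubert variety consists of the flags $\mathcal F$ such that, for $1\le j<k$,
\[
\mathcal E_j\subset\mathcal F_{k+j+1},\qquad \dim(\mathcal F_{j+1}\cap\mathcal E_{k+j-1})\ge j.
\]
Write $\mathbb C^{2k}=A\oplus B$ with $A=\mathcal E_k$. Near the points in question, $\mathcal F_k$ is the graph of a map $\varphi:A\to B$. The flags $\mathcal E$ and $\mathcal F$ induce flags $A_\bullet,B_\bullet$ and $A'_\bullet,B'_\bullet$, and the conditions become
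\[
\varphi(A_j)\subset B'_{j+1},\qquad \operatorname{rank}(A'_{j+1}\to B/B_{j-1})\le1.
\]
At $z$ we have $\varphi=0$ and both pairs of flags are opposite. At $zs_i$ one pair degenerates in codimension one. Transposition preserves the form of the conditions, so we may assume $i<k$.

\emph{The point $z$.} A transversal slice is the variety $X$ of $k\times k$ matrices such that, for each $l<k$, column $\varphi_l$ lies in $\mathbb C^{l+1}$, and the submatrix with rows $\le l+1$ and columns $\ge l$ has rank at most one. It is a normal cone, hence irreducible, of dimension $2k-1$.

Let $b_1,\dots,b_k$ be the standard basis and put $m_0=\mathbb Cb_1$. Let $\widetilde X$ parametrize lines $m_l\subset m_{l-1}\oplus\mathbb Cb_{l+1}$ for $1\le l<k$, together with vectors $\varphi_l\in m_l$ and $\varphi_k\in m_{k-1}$. This is a vector bundle over a tower of $k-1$ projective lines, and it resolves $X$. Stratify it by the normal crossing divisors
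\[
\{\varphi_l=0\},\qquad\{m_l=\mathbb Cb_{l+1}\},\qquad\{m_l=m_{l-1}\}.
\]
On a given stratum, call $m_l$ \emph{determined} if one of the following holds: $\varphi_l\ne0$; or $l=k-1$ and $\varphi_k\ne0$; or $m_{l+1}$ is determined and is not $\mathbb Cb_{l+2}$. Such a line can be recovered from $\varphi$. So if $\delta$ lines are undetermined, the fibres on the stratum have dimension at most $\delta$.

Suppose $\delta>0$. Each undetermined line puts the stratum on a divisor of the first kind, and the last one puts it on a further divisor of the first or second kind. The codimension is thus at least $\delta+1$, and the resolution is small. The required stalk is $H^{2k-2}$ of the tower, which is nonzero.

\emph{The point $zs_i$.} Let $A_i$ be spanned by $a_1,\dots,a_{i-1},\epsilon a_i+a_{i+1}$, where $a_1,\dots,a_k$ is the basis of $A$ and $\epsilon$ is a parameter. For $i=k-1$ the slice is $X\times\mathbb C$. For $i<k-1$, the $(i+2,i)$ entry becomes a new coordinate $\epsilon'$, and the slice is
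\[
\{(\varphi,\epsilon,\epsilon')\in X\times\mathbb C^2:\ \epsilon\epsilon'=-\varphi_{i+2,i+1}\}.
\]
On $\widetilde X$ the divisor of $\varphi_{i+2,i+1}$ is $\{\varphi_{i+1}=0\}+\{m_{i+1}=m_i\}$. The pullback of the slice therefore has ordinary threefold double points transversally along the locus where both divisors meet and $\epsilon=\epsilon'=0$. Blowing up $\{\epsilon=0,\ m_{i+1}=m_i\}$ resolves them, with fibres $\mathbb P^1$.

Away from the exceptional locus, codimensions of strata and the bounds on fibres are as before. An exceptional stratum has fibres of dimension at most $\delta+1$. It has the same codimension as the stratum of $\widetilde X$ below it. This is at least $\delta+2$: for $\delta=0$ both divisors contribute, and for $\delta>0$ the divisor of the third kind has not yet been counted.

So we again have a small resolution. In either case its central fibre has dimension $k-1$, and the required stalk is $H^{2k-1}$ of this fibre, which is zero.
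\end{proof}

\subsection{The extension}\label{SS:ext}

Choose integers $r_1,\dots,r_K$ with $r_{i+1}=r_i$ for $i=1,k+1$, and $r_{i+1}=r_i+1$ otherwise. Put $\varpi(j)=j$ for $j\le k$ and $\varpi(j)=j+p-K$ for $j>k$. Let $\lambda(w)$ be the weight with beads $\varpi(w(i))-pr_i$. These beads occupy the consecutive runners $1-k,\dots,k$.

The weight $\lambda(y)$ is restricted. The gaps of $\lambda(z)$ are $1$ for $i=1,k,k+1$, and $p+1$ otherwise. So, up to a determinant twist, $\lambda(z)=p\zeta$ with $\zeta_1-\zeta_K=K-4$. We also record that
\begin{equation}\label{E:ends}
\lambda(y)_1-\lambda(z)_1=p-k,\qquad \lambda(z)_K-\lambda(y)_K=p-K+2.
\end{equation}
Let $\lambda^\circ$ be obtained from $\lambda(y)$ by lowering the bead on runner $3$ to runner $2$. It is again restricted.

\begin{prop}\label{P:ext}
We have $\Ext^1_{GL_K}(L(\lambda(z)),L(\lambda(y)))\ne0$. Moreover, $L(\lambda(z))$ is a submodule of the cokernel of the dot on $F_2L(\lambda^\circ)$.
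\end{prop}

\begin{proof}
We claim that, for dominant $\lambda(w)$, the group $\Ext^1(\Delta(\lambda(w)),L(\lambda(y)))$ has the same dimension as $\mathcal H^{-\ell(w)-1}(\mathrm{IC}_y)_w$, with coefficients in characteristic $p$.

By the translation principle we may replace $\varpi$ by the identity. The coefficients of the simple roots in $\lambda(y)-\lambda(w)$ are then at most $K^2/4<p$. Changing $r_i$ to $i$ adds $p\tau$ to both weights, with $\tau$ dominant. The module $L(\lambda(y))\otimes L(\tau)^{(1)}$ contains the $B^+$-submodule $L(\lambda(y))\otimes p\tau$, and the quotient has no weights $\ge\lambda(w)+p\tau$. Since $\Ext^1(\Delta(\mu),M)=H^1(B^+,M\otimes(-\mu))$, the Ext group is unchanged.

The weights now lie in $(p-1)\rho+S_K\rho$, so the group can be computed in Soergel's modular category $\mathcal O$. For $p>h$, Achar and Riche \cite[\S2.6]{AR} give an equivalence between this category and Bruhat-constructible perverse sheaves on the flag variety. It sends the simple and Weyl modules of highest weight $(p-1)\rho+v\rho$ to the simple and standard sheaves labelled by $v^{-1}w_0$. In our notation the label is $w_0ww_0$. Conjugation by $w_0$ preserves stalks, so the claim follows.

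The Weyl module $\Delta(\zeta)$ is simple, since $2K<p$. Hence the radical $R$ of $\Delta(\lambda(z))$ is generated by the vectors $e_{i+1,i}v$ with $i\ne1,k,k+1$, where $v$ is the highest weight vector. These are highest weight vectors of weights $\lambda(zs_i)$. Therefore
\[
\Ext^1(R,L(\lambda(y)))\hookrightarrow\bigoplus_i\Ext^1(\Delta(\lambda(zs_i)),L(\lambda(y)))=0,
\]
by Lemma \ref{L:IC}. So $\Ext^1(L(\lambda(z)),L(\lambda(y)))$ surjects onto $\Ext^1(\Delta(\lambda(z)),L(\lambda(y)))$, which is nonzero.

By (F5) and (F6), the image of the dot on $F_2L(\lambda^\circ)$ is $L(\lambda(y))$, and $E_2L(\lambda(z))=0$. By adjunction, $\Ext^*(L(\lambda(z)),F_2L(\lambda^\circ))=0$. The second statement follows from the long exact sequence.
\end{proof}

\section{The counterexample}\label{S:counter}

\subsection{The weights}\label{SS:weights}

Put $K=2\lfloor\sqrt p/2\rfloor$, and write
\[
p=d(2K-2)+K+r+1,\qquad 1\le r\le 2K-2.
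\]
Set $m=dK+2K+r+3$. Then $d=O(\sqrt p)$ and $m=p/2+O(\sqrt p)$.

A \emph{run} is a string of beads with all gaps equal to $1$. A \emph{cell} is a translate of the beads of $\lambda^\circ$, with an extra empty runner inserted after runner $3$. Thus the $j$th cell occupies an interval of $K+1$ runners. It has two beads on some runner $a_j$, none on $a_j+1$ or $a_j+2$, and one on each of the others.

Let $\bar S$ be the restricted simple $GL_{m-1}$-module whose beads form the following groups, in order:
\begin{enumerate}
\item $K$ beads on runner $0$;
\item a cell;
\item a run of $r$ beads;
\item $d-1$ further cells;
\item a run of $K+2$ beads.
\end{enumerate}
The cells and runs occupy adjacent intervals of runners, descending from runner $-3$. The gaps between the groups are determined by restrictedness. Put
\[
N=F_{a_1}\cdots F_{a_d}\bar S,
\]
and let $\fn$ be the ideal generated by the dots $x_1,\dots,x_d$ of this word.

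Closing up the empty runners $a_j+2$, $-2$ and $-1$ by moving single beads is an equivalence. It does not change the part $p\sigma$ of a highest weight $\kappa+p\sigma$, where $\kappa$ is restricted. By Lemma \ref{L:couple}(1) and the compatibility of translation functors, it carries $N$ and $\fn N$ to the modules defined in the same way without these runners. We call this the \emph{packed form}.

By Lemma \ref{L:couple}(1), the top layer of $N/\fn N$, for the Levi subgroup defined by the groups, is a tensor product. Its factor for a cell is, in packed form, the cokernel in Proposition \ref{P:ext}. Take the highest weight vector of $L(\lambda(z))$ in each such factor, and the highest weight vector in each of the other factors. Their product is a highest weight vector $v\in N/\fn N$, of weight $\bar\nu$ say.

Let $\nu$ be the weight of $GL_m$ obtained by placing a new first bead $p+1$ above the first bead of $\bar\nu$. Write $\nu=\kappa+p\sigma$ with $\kappa$ restricted, and put $\bar\sigma=(\sigma_2,\dots,\sigma_m)$.

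In packed form, the gaps of $\bar\nu$ between groups are congruent to $1$ modulo $p$. By (\ref{E:ends}) they equal $2p+1$ between two cells, and $p+1$ otherwise. Hence $\sigma_1-\sigma_m=1+d(K-2)$, and so $\sigma_1-\sigma_m+m-1=p+K+2$. After a translation, the beads of $\sigma$ are
\begin{equation}\label{E:sigma}
p+K+2;\quad p+K,\dots,p+1;\quad\text{some beads in }[K+3,\,p-1];\quad K+1,\dots,1,0.
\end{equation}

\begin{lemma}\label{L:tilt}
\textup{(1)} The Weyl module $\Delta(\bar\sigma)$ is simple. The radical of $\Delta(\sigma)$ is a simple module $L(\sigma')$ with $\sigma'_1=\sigma_1-1$.

\textup{(2)} Let $T_1\subset T_0$ be tilting modules all of whose weights $\tau$ satisfy $\tau_1\le\sigma_1$ and $\tau_m\ge\sigma_m$. Then $L(\sigma)$ is not a submodule of $T_0/T_1$.
\end{lemma}

\begin{proof}
Consider the dominant weights linked to $\sigma$ with all beads in $[0,p+K+2]$. By (\ref{E:sigma}), only the beads on runners $K+2$, $K+1$ and $0$ can vary, and exactly one of these three is at least $p$. Call the resulting weights $\sigma$, $\sigma'$ and $\sigma''$, respectively.

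In Jantzen's sum formula, a pair of beads $\beta>\beta'+p$ contributes only if neither $\beta-p$ nor $\beta'+p$ is a bead. The sums for $\sigma,\sigma',\sigma''$ and $\bar\sigma$ are therefore
\[
\chi(\sigma')-\chi(\sigma''),\qquad\chi(\sigma''),\qquad0,\qquad0.
\]
This proves (1). It also shows that the socles of $\Delta(\sigma),\Delta(\sigma'),\Delta(\sigma'')$ are $L(\sigma'),L(\sigma''),L(\sigma'')$.

A Weyl filtration of $T_i$ now gives $\Hom(L(\sigma),T_i)=0$ and
\[
\dim\Hom(L(\sigma'),T_i)\le(T_i:\Delta(\sigma))=\dim\Hom(\Delta(\sigma),T_i).
\]
So the restriction map $\Hom(\Delta(\sigma),T_i)\to\Hom(L(\sigma'),T_i)$ is bijective. Its cokernel is $\Ext^1(L(\sigma),T_i)$, which therefore vanishes. This gives (2).
\end{proof}

\subsection{A simple submodule}

\begin{lemma}\label{L:simple}
The vector $v$ generates a simple submodule of $N/\fn N$.
\end{lemma}

\begin{proof}
We work in packed form, with $G=GL_{m-1}$. First we show that $e_{i+1,i}v=0$ for all $i\ge K$. Inside a cell or a run this is clear, since the corresponding simple module is a Frobenius twist, up to a power of the determinant.

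Suppose $i>K$ separates two groups, with beads $i$ and $i+1$ of $\bar\nu$ on runners $a+1$ and $a$. By (F6), $F_a\bar S=0$. The letter $a$ is distant from every $a_j$, so $F_aN=0$. If $e_{i+1,i}v$ were nonzero, it would be a highest weight vector of weight $\bar\nu-\alpha_i$, because $p$ divides $\bar\nu_i-\bar\nu_{i+1}$. But $F_aL(\bar\nu-\alpha_i)\ne0$ by (F6), a contradiction. For $i=K$, use the same argument in the top layer for $GL_{K-1}\times GL_{m-K}$.

After a determinant twist, $\bar\nu=\gamma+p\bar\sigma$, where
\[
\gamma=(p-1)(K-1,K-2,\dots,1,0,\dots,0).
\]
The first $K$ coordinates of $\bar\sigma$ are equal. Let $P$ be the $G_1B^+$-module generated by $v$. By the previous paragraphs, the weights of $P\otimes(-p\bar\sigma)$ are nonnegative in the coordinates $i\ge K$.

Let $L(\gamma')\otimes p(\bar\sigma+\tau)$ be a composition factor of $P$, with $\gamma'$ restricted and with last coordinate in $[0,p-1]$. That coordinate occurs in every position among the weights of $L(\gamma')$. Hence $\tau_i\ge0$ for $i\ge K$. If $\bar\sigma+\tau$ is dominant, it follows that all $\tau_i\ge0$, so $|\gamma'|\le|\gamma|$. But $\gamma$ is a $p$-core, and $\gamma'$ is a partition with the same number of beads on each runner. This forces $\gamma'=\gamma$ and $\tau=0$.

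Coinduction from $G_1B^+$ to $G$ is right exact, and it kills the factors for which $\bar\sigma+\tau$ is not dominant. So the $G$-module generated by $v$ is a quotient of $L(\gamma)\otimes\Delta(\bar\sigma)^{(1)}$. This is simple by Lemma \ref{L:tilt}(1).
\end{proof}

\subsection{Moving the first bead}

Layers now refer to $GL_1\times GL_{m-1}$. Place a new first bead $1$ above the first bead of $\bar S$, so that it lies on runner $1$. This gives a restricted simple $GL_m$-module $S_0$. Put $M=F_{a_1}\cdots F_{a_d}S_0$. By Lemma \ref{L:couple} and the remark following it, $M$ has top layer $N$ and is generated by $N$ over the Lie algebra. Define
\[
A=F_{p-2}\cdots F_2F_1M,\qquad X=F_0F_{-1}A,\qquad Y=F_{-1}F_0A.
\]
Let $\psi:Y\to X$ exchange the last two letters.

We apply (\ref{E:verma}) repeatedly to the Verma module covering $M$. The result of applying a word is filtered by Verma modules, one for each way of dividing the letters between the first bead and $N$. The first bead can only take an initial segment of the sequence $1,2,3,\dots$. In particular, the top layer of $X$ is $N$, and $Y$ is zero in that degree. We regard $v$ as a vector of weight $\nu$ in the top layer of
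\[
\bar X=X/(\psi Y+\fn X).
\]

\begin{lemma}\label{L:sweep}
\textup{(1)} The last dot on $F_{-1}A$ is zero.

\textup{(2)} Every weight $\mu$ of the radical of the submodule $\langle v\rangle\subset\bar X$ satisfies $\mu_1<\nu_1-p$.
\end{lemma}

\begin{proof}
A weakly increasing subsequence of the runners of $\bar S$ lies in a single group, and has length at most $K$. Since $N$ already has $K$ beads on runner $p=0$, Lemma \ref{L:thick} gives
\begin{equation}\label{E:blocked}
F_{p-1}F_{p-2}\cdots F_lN=0\qquad(1\le l\le p-1).
\end{equation}
So in $F_{-1}A$ all letters go to the first bead. This proves (1).

Now exchange two letters $l-1$ and $l$ in the word $(1,2,\dots,p-1)$. The first bead can no longer take any of $l,\dots,p-1$. In the part of the word that goes to $N$, these letters can be moved to the front past distant letters. By (\ref{E:blocked}), the new word kills $M$.

Let $\pi:M\otimes V^{\otimes p}\to\bar X$ be the projection, and let $\Omega_i$ be the operator $\Omega$ at the $i$th step. On the eigenspaces concerned, $\psi_i$ is an invertible multiple of the intertwiner $s_i+(\Omega_i-\Omega_{i+1})^{-1}$. We have shown that $\pi\psi_i=0$ for $i<p-1$, and for $i=p-1$ this holds by definition. So the transposition $s_i$ acts on $\bar X$ as $(\Omega_{i+1}-\Omega_i)^{-1}$. This operator is unipotent with square one, so it is the identity. Thus $\pi$ factors through $M\otimes S^pV$.

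By Lemma \ref{L:couple}(1), $\Omega_1$ acts on $F_1M$ as the scalar $1$. Let $v_1,\dots,v_m$ be the standard basis of $V$. For $w\in M$, $g\in S^{p-1}V$ and $i>1$, it follows that
\[
\pi(e_{i1}w\otimes v_1g)=\pi\Bigl(w\otimes v_ig-\sum_{i'>1}e_{ii'}w\otimes v_{i'}g\Bigr).
\]
Consider a tensor in layer $j\le p$ whose first factor lies in a positive layer of $M$. Its second factor is divisible by $v_1$. Since $M$ is generated from $N$ by the $e_{i1}$, the relation above lowers the layer of the first factor. So layer $j$ of $\bar X$ is spanned by the image of $(N/\fn N)\otimes v_1^{p-j}S^jV''$.

Let $U$ be the unipotent radical of the parabolic subgroup. Send $w\in\bar X$ to the function on $U$ whose value at $g$ is the top component of $gw$. This takes the spanning space above isomorphically onto $(N/\fn N)\otimes\Bbbk[U]_j$. Hence a submodule of $\bar X$ with zero top layer vanishes in all layers $j\le p$. By Lemma \ref{L:simple}, the radical of $\langle v\rangle$ is such a submodule.
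\end{proof}

\subsection{Replacing $\psi$ by dots}

Proposition \ref{P:sum} applies to dots, and not to $\psi$. We therefore add one more letter. Put
\[
Z'=F_0F_0F_{-1}A=F_0X,\qquad Z=F_0F_{-1}F_0A=F_0Y,\qquad Z''=F_{-1}F_0F_0A.
\]
Write $\xi_1,\xi_2,\xi_3$ and $\psi_1,\psi_2$ for the operators on the last three letters of these words, and put
\[
\fm Z=\fn Z+\xi_2Z+\xi_3Z.
\]

The first bead starts by moving along empty runners. Let $S$ be the restricted simple module obtained from $S_0$ by moving it to the runner just before the last run. Then $A$ is obtained from $S$ by a word whose letters are all distant from $0$. By (F5) and Lemma \ref{L:divide},
\begin{equation}\label{E:nil}
\xi_1^K=0\ \text{ on }Z,\qquad (u-\xi_1)(u-\xi_2)\mid u^K\ \text{ on }Z''.
\end{equation}
By Lemma \ref{L:sweep}(1), $\xi_1=0$ on $Z'$.

\begin{lemma}\label{L:dots}
There is a homomorphism $\bar X\to E_0(Z/\fm Z)$ that does not kill $v$.
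\end{lemma}

\begin{proof}
Let $J=\psi_1\psi_2\xi_3^{K-1}:Z'\to Z$, and let $\iota=E_0(J)\eta:X\to E_0Z$ be its adjoint. Write $h_i$ for the complete symmetric polynomials. By (F2), on $Z$ we have
\begin{align*}
J\psi_1&=\psi_2\psi_1\xi_2^{K-1}\psi_2\pm\xi_3^{K-1}\\
&=\psi_2\xi_1^{K-1}\psi_1\psi_2\pm(\xi_3-\xi_2)h_{K-2}(\xi_1,\xi_3)\pm\xi_3^{K-1}.
\end{align*}
By (\ref{E:nil}), $h_{K-1}(\xi_1,\xi_2)=0$ on $Z''$. So $\xi_1^{K-1}$ is a multiple of $\xi_2$ there, and $\psi_2\xi_2=\xi_3\psi_2$. Hence $J\psi_1Z\subset\fm Z$. Since $\psi_1=F_0(\psi)$, the map $\iota$ descends to $\bar X\to E_0(Z/\fm Z)$.

Next, on $Z'$ we have
\[
\psi_2\psi_1J=\pm\psi_2\xi_3^{K-1}=\pm\bigl(\xi_2^{K-1}\psi_2+h_{K-2}(\xi_2,\xi_3)\bigr).
\]
The module $X$ has $K$ beads on runner $0$ and one on runner $1$. By (F3), $\varepsilon E_0(\psi_2\psi_1)\iota$ is a nonzero scalar. So $\iota$ has a left inverse commuting with $\fn$.

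On $Z$, both $\xi_3-\xi_2=\pm\psi_2^2$ and $\xi_2=\pm\xi_2\psi_2\psi_1\psi_2$ have image in $\psi_2Z''$. The second identity follows from the braid relation and the vanishing of $\xi_1$ on $Z'$. In $Z''$ the first bead cannot take a letter $0$, so $\nu$ is not a weight of $E_0Z''$. Thus $E_0(\fm Z)$ and $\fn E_0Z$ have the same $\nu$-weight space.

If the image of $v$ were zero, the left inverse would show that a lift of $v$ lies in $\fn X$. This contradicts $v\ne0$.
\end{proof}

\begin{lemma}\label{L:bound}
The modules $E_0Z$ and $E_0(\fm Z)$ have level $p/2+O(\sqrt p\log p)$.
\end{lemma}

\begin{proof}
The module $E_0Z$ has level $m$. For the other one, consider $W=F_1^2Z$ as a word applied to $S$. The following subwords are ports:
\begin{itemize}
\item the initial letters $F_{a_j}$, with polynomials $u-x_j$;
\item the letter $F_{-3}$, with polynomial $u-\xi_2$;
\item the first letter $F_0$, with polynomial $u-\xi_1$;
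\item the final $F_1^2$, with polynomial $(u-\xi_1)(u-\xi_3)$.
\end{itemize}
The second and fourth polynomials are given by Lemma \ref{L:divide}.

We have $x_j^2=0$ by (F5). On $Z$,
\[
\xi_2(\xi_1-\xi_2)=\pm\psi_1\xi_1\psi_1=0,\qquad \xi_3^K(\xi_3-\xi_2)=\pm\psi_2\xi_2^K\psi_2=0.
\]
With (\ref{E:nil}) this gives $\xi_1^K=\xi_2^{K+1}=\xi_3^{2K+1}=0$.

For large $p$ there are more than $p/3$ consecutive spare runners. By Proposition \ref{P:sum}, $F_1^2(\fm Z)$ has level $m+O((d+K)\log p)$. By (F1), $\fm Z$ is a summand of $E_1^2F_1^2(\fm Z)$, so it has the same level. So does $E_0(\fm Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Let $n$ be at least the level in Lemma \ref{L:bound}, and suppose that (B) holds for $GL_n$. By Lemmas \ref{L:level} and \ref{L:M}(3), the modules
\[
T_1=\bM_\kappa(E_0(\fm Z))\ \subset\ T_0=\bM_\kappa(E_0Z)
\]
are tilting.

The module $E_0Z$ is a quotient of the same word applied to the Weyl module covering $S$. Following the first and last beads by (F1), we see that its weights $\mu$ satisfy $\mu_1\le\nu_1$ and $\mu_m\ge\nu_m$. By Lemma \ref{L:M}(1), the weights $\tau$ of $T_0$ satisfy $\tau_1\le\sigma_1$ and $\tau_m\ge\sigma_m$.

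Let $P$ be the image of $\langle v\rangle$ in $E_0(Z/\fm Z)$. It is nonzero by Lemma \ref{L:dots}, so it maps onto $L(\nu)$. Hence the submodule $\bM_\kappa(P)$ of $T_0/T_1$ maps onto $L(\sigma)$. By Lemmas \ref{L:sweep}(2) and \ref{L:M}(1), all weights $\tau$ of the kernel satisfy $\tau_1\le\sigma_1-2$.

A nonzero vector of weight $\sigma$ in $\bM_\kappa(P)$ therefore generates a quotient of $\Delta(\sigma)$ in which $L(\sigma')$ does not occur. By Lemma \ref{L:tilt}(1), this quotient is $L(\sigma)$. This contradicts Lemma \ref{L:tilt}(2).

So (B) fails for $GL_n$, and hence for $SL_n$. By \cite{KN}, (A) fails as well. \qed

\section{Future Directions}

The error term has two sources. We lose $O(\sqrt p)$ in the choice of weights, and a further factor $\log p$ in Proposition \ref{P:sum}. We do not know whether $n(p)-p/2$ is bounded. In the other classical types, Levi subgroups of type $A$ carry Theorem \ref{T:main} only up to $p\approx h$. It would be interesting to know whether the threshold is near $2h$ in those types too.

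Two questions are left open by our argument. The first is whether the projective $G_1$-modules in this range have $G$-structures that are not tilting, as happens for $G_2$ in characteristic $2$ \cite{DG}. The second is Sobaje's conjecture \cite{So} that the orbit multiplicities of $q(\lambda)$ are monotone. Theorem \ref{T:main} shows that, for most primes between $h$ and $2h$, this conjecture cannot be obtained by identifying $q(\lambda)$ with $t(\lambda)$.

\end{document}
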